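\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}{Notation}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cQ}{\mathcal{Q}}
\numberwithin{equation}{section}

\title{Global uniqueness of radial potentials from Dirichlet eigenvalues alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a radial potential from Dirichlet eigenvalues, without norming constants and without any smallness assumption. First, we show that three angular momenta suffice. If $\ell_1-\ell_2$ is odd, every $q\in H^1(0,1)$ is determined among all square-integrable potentials by its spectra for $\ell_1,\ell_2,\ell_3$, as soon as $\ell_3$ exceeds a threshold depending only on $\ell_1$, $\ell_2$ and $\|q'\|_{L^2}$. Next, we remove the angular momentum labels. In every dimension $d\ge2$, the Dirichlet spectrum of the unit ball with a bounded radial potential determines both the ball and the potential, among all smooth domains and all bounded potentials, radial or not. The proofs rest on a trace identity linking three spectra and on a wave trace formula for measurable potentials.
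\end{abstract}

\section{Introduction}

How much of a Schr\"odinger operator can be read from its eigenvalues? The question is already delicate for a spherically symmetric potential in the unit ball of $\R^3$. An expansion in spherical harmonics leads, for each angular momentum $\ell\in\N=\{0,1,2,\dots\}$, to the problem
\begin{equation}\label{eq:radial}
H_\ell(q)u:=-u''+\Bigl(\frac{\ell(\ell+1)}{x^2}+q(x)\Bigr)u=\lambda u,\qquad x\in(0,1),
\end{equation}
with $u(x)=O(x^{\ell+1})$ at the origin and $u(1)=0$. All potentials in this paper are real. For $q\in L^2(0,1)$ the spectrum of $H_\ell(q)$ is discrete and simple. We write $q\sim_\ell\tilde q$ when $H_\ell(q)$ and $H_\ell(\tilde q)$ have the same spectrum, and we denote the norm of $L^2(0,1)$ by $\|\cdot\|$.

One spectrum together with its norming constants determines $q$, whereas one spectrum alone leaves an infinite-dimensional set of possibilities \cite{PT,GR,Ca,Se}. Norming constants require measurements on the eigenfunctions, so one would like to replace them by further eigenvalues.

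Shubin Christ \cite{Sh} and Carlson and Shubin \cite{CS} showed that two spectra with $\ell_1-\ell_2$ odd leave, locally, at most a finite-dimensional ambiguity. Rundell and Sacks \cite{RS} conjectured that any two spectra determine $q$. Gobin, Gr\'ebert, Helffer and Nicoleau \cite{GGHN} obtained uniqueness in a neighborhood of $q=0$ for the pairs $(0,1)$, $(1,2)$ and $(0,3)$, and they later proved local results of the same kind for Dirac systems \cite{GGHN2,GGHN3}. Their global result, which is deduced from a theorem of Ramm \cite{Ra}, needs infinitely many spectra, with $\sum 1/\ell_k=\infty$.

Two questions about global uniqueness are left by these works. Can a \emph{finite} number of spectra determine a large potential among all others? And is the potential determined by the bare list of eigenvalues of the ball, in which the angular momenta are \emph{not labelled}? We give positive answers to both. We begin with the observation that the M\"untz condition can be dropped.

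\begin{thm}[Infinitely many spectra]\label{thm:infinite}
If $q,\tilde q\in L^2(0,1)$ and $q\sim_\ell\tilde q$ for infinitely many $\ell$, then $q=\tilde q$.
\end{thm}

The main obstacle in passing to finitely many spectra is that the competitor $\tilde q$ may be arbitrarily large. We control it by an exact identity. Let $\cQ$ be the set of $q\in L^2(0,1)$ for which there is a number, necessarily unique and denoted by $q(0)$, such that
\[
[q]:=\bigl\|\,(q-q(0))/x\,\bigr\|<\infty .
\]
This condition only concerns the behavior of $q$ at the origin. By Hardy's inequality, $\cQ$ contains $H^1(0,1)$, and $[q]\le2\|q'\|$ there.

\begin{thm}[Trace identity]\label{thm:trace}
Let $\ell_1,\ell_2,\ell_3$ be distinct and not all of the same parity. Suppose that $q\in\cQ$, $\tilde q\in L^2(0,1)$ and $q\sim_{\ell_i}\tilde q$ for $i=1,2,3$. Then $\tilde q\in\cQ$, $\tilde q(0)=q(0)$, and
\begin{equation}\label{eq:trace}
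\int_0^1\Bigl(\frac1{x^2}-1\Bigr)\bigl(\tilde q(x)-q(0)\bigr)^2dx
=\int_0^1\Bigl(\frac1{x^2}-1\Bigr)\bigl(q(x)-q(0)\bigr)^2dx .
\end{equation}
\end{thm}

In particular, any such triple of spectra determines a constant potential within $L^2(0,1)$. For general potentials we obtain our first main result.

\begin{thm}[Global uniqueness from three spectra]\label{thm:three}
Let $\ell_1-\ell_2$ be odd and let $M>0$. There is an integer $\ell_*=\ell_*(\ell_1,\ell_2,M)$ such that the following holds for every $\ell_3\ge\ell_*$.
\begin{enumerate}[(i)]
\item Each $q\in\cQ$ with $[q]\le M$ is determined, among all potentials in $L^2(0,1)$, by its Dirichlet spectra for $\ell_1,\ell_2,\ell_3$.
\item These three spectra separate the points of $\{q\in L^2(0,1):\|q\|\le M\}$.
\end{enumerate}
\end{thm}

We turn to the second question, in any dimension $d\ge2$. Let $\Omega\subset\R^d$ be a bounded open set with smooth boundary and let $V\in L^\infty(\Omega)$. Denote by $E_1(\Omega,V)\le E_2(\Omega,V)\le\cdots$ the Dirichlet eigenvalues of $-\Delta+V$, repeated according to multiplicity. When $\Omega$ is the unit ball $B$, we write $E_j(V)$, and $\overline V(r)$ stands for the mean of $V$ over the sphere of radius $r$. Our second main result is the following.

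\begin{thm}[Global uniqueness from the unlabelled spectrum]\label{thm:ball}
Let $d\ge2$.
\begin{enumerate}[(i)]
\item If $V,\tilde V\in L^\infty(B)$ and $E_j(V)-E_j(\tilde V)=o(j^{-1/(2d)})$ as $j\to\infty$, then $V$ and $\tilde V$ have the same spherical means for almost every radius.
\item Let $q\in L^\infty(0,1)$. If $E_j(\Omega,V)=E_j\bigl(B,q(|\cdot|)\bigr)$ for all $j$, then there is $x_0\in\R^d$ such that $\Omega=x_0+B$ and $V(x)=q(|x-x_0|)$ almost everywhere.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem~\ref{thm:three} uses one spectrum more than the conjecture of Rundell and Sacks, and it does not decide that conjecture. The threshold $\ell_*$ comes from a compactness argument and is not explicit. Theorem~\ref{thm:ball}(ii) is false for $d=1$, already for $q=0$ \cite{PT}.
\end{rem}

The results closest to Theorem~\ref{thm:ball} that we know of are the following. Kac \cite{Kac} treated the ball without a potential. Datchev, Hezari and Ventura \cite{DHV} determine monotone radial potentials on $\R^d$ among smooth ones, using the spectra of $-h^2\Delta+V$ for a sequence $h\to0$. De Hoop, Ilmavirta and Katsnelson \cite{dHIK} exclude isospectral deformations of smooth radial wave speeds, under nondegeneracy hypotheses. Zelditch \cite{Ze} determines analytic surfaces of revolution within a class of such surfaces.

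Our proofs use several known ideas. The identity \eqref{eq:trace} comes, like the classical trace formulas, from the expansion of a perturbation determinant. The new point is that three angular momenta allow one to cancel every term, up to order five, that has no sign or has no meaning for rough potentials. Section~\ref{sec:two} is a nonlinear, weighted version of the Fredholm analysis of \cite{Sh,CS}, and it uses the transformation operators of \cite{GR,RS}. Reading integrals over closed orbits from the wave trace goes back to \cite{GM,GK}. Poisson summation over the quantum numbers is the method of Berry and Tabor \cite{BT}. It was used for the disk in \cite{CGJ}, and together with an Abel transform in \cite{dHIK}. The last step in the proof of Theorem~\ref{thm:ball} is the variational argument familiar from Ambarzumian's theorem \cite{Am}.

\section{Strategy of the Proof}

\subsection{Three angular momenta}

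\begin{nota}
For two potentials $q,\tilde q\in L^2(0,1)$ we set $\zeta=\tilde q-q$. We also use the weaker norm
\[
\|f\|_*^2=\int_0^1(1-x)f(x)^2\,dx .
\]
A pair $(q,\tilde q)$ is called $M$-admissible if $q\ne\tilde q$, $\|q\|\le M$ and $\|\tilde q\|_*\le M$. Its direction is the unit vector $\zeta/\|\zeta\|$.
\end{nota}

The next two propositions are proved in Sections~\ref{sec:green} and~\ref{sec:two}. Theorem~\ref{thm:trace} is proved in Section~\ref{sec:trace}.

\begin{prop}[Large angular momenta]\label{prop:large}
Consider a sequence of $M$-admissible pairs, each isospectral for some angular momentum, and suppose that these angular momenta tend to infinity. Then the directions of the pairs tend weakly to zero in $L^2(0,1)$.
\end{prop}

\begin{prop}[Two spectra of opposite parity]\label{prop:two}
Let $\ell_1-\ell_2$ be odd, and consider the pairs in $L^2(0,1)$ such that $q\sim_{\ell_1}\tilde q$ and $q\sim_{\ell_2}\tilde q$.
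\begin{enumerate}[(i)]
\item The directions of those pairs which are $M$-admissible form a relatively compact subset of $L^2(0,1)$.
\item For every such pair, $\zeta\in H^1(0,1)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:infinite} and~\ref{thm:three}]
Theorem~\ref{thm:infinite} is Proposition~\ref{prop:large} applied to a constant sequence.

A relatively compact sequence of unit vectors cannot tend weakly to zero. The two propositions therefore give an $\ell_*>\max(\ell_1,\ell_2)$ such that no $M$-admissible pair is isospectral for $\ell_1$, $\ell_2$ and some $\ell_3\ge\ell_*$. Since $\|\cdot\|_*\le\|\cdot\|$, this proves Theorem~\ref{thm:three}(ii).

For (i), let $\tilde q\in L^2(0,1)$ have the same three spectra as $q$, and subtract $q(0)$ from both potentials. Then $\|q\|\le[q]\le M$. Since $1-x\le x^{-2}-1$, Theorem~\ref{thm:trace} gives $\|\tilde q\|_*\le M$. The pair would be $M$-admissible if $\tilde q\neq q$, so $\tilde q=q$.
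\end{proof}

\subsection{The spectrum of the ball}

For $f\in L^\infty(0,1)$ define the Abel transform
\[
\mathcal Af(b)=\int_b^1\frac{r f(r)}{\sqrt{r^2-b^2}}\,dr,\qquad 0\le b\le1 .
\]
It is half the integral of $f(|x|)$ over a chord at distance $b$ from the center. In the variable $b^2$ it is the convolution of a bounded function with an integrable one, so it is continuous. Moreover $\mathcal A$ is injective, because $\int_0^1 b^j\mathcal Af\,db$ is a positive multiple of $\int_0^1r^{j+1}f\,dr$ for each $j\in\N$.

\begin{thm}[Integrals over chords]\label{thm:chord}
Let $p\ge5$ be a prime, let $1\le m<p/2$ be an integer, and put $\alpha_0=\pi m/p$ and $T=2p\sin\alpha_0$. Fix $\chi\in C_c^\infty(1,2)$ with $\int s^{d-5/2}\chi(s)\,ds=1$. Let $f_K(E)=e^{iT\sqrt E}\chi(\sqrt E/K)$ for $E>0$, and $f_K(E)=0$ otherwise. Then, for every $V\in L^\infty(B)$,
\begin{equation}\label{eq:chord}
\lim_{K\to\infty}K^{\frac32-d}\sum_j\bigl[f_K(E_j(V))-f_K(E_j(0))\bigr]=C_{m,p}\;\mathcal A\overline V(\cos\alpha_0),
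\end{equation}
where
\[
C_{m,p}=\frac{2(-1)^{md}\,i^{-p}e^{i\pi/4}}{(d-2)!}\sqrt{\frac p\pi}\;\sin^{3/2}\!\alpha_0\,\cos^{d-2}\!\alpha_0\ne0 .
\]
\end{thm}

Here $T$ is the length of the billiard orbit with $p$ reflections and winding number $m$. The proof occupies Section~\ref{sec:chord}.

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
(i) By Weyl's law, only indices $j\asymp K^d$ contribute to \eqref{eq:chord}. Since $f_K'=O(K^{-1})$, the sums for $V$ and $\tilde V$ differ by $o(K^{d-3/2})$. Hence the Abel transforms of the two spherical means agree at all points $\cos(\pi m/p)$. These points are dense in $[0,1]$, and we conclude by continuity and injectivity.

(ii) A bounded potential moves the eigenvalues by a bounded amount. Thus the first two heat invariants \cite{MS} are unaffected:
\[
\sum_je^{-tE_j(\Omega,V)}=(4\pi t)^{-d/2}\Bigl(|\Omega|-\tfrac12\sqrt{\pi t}\,|\partial\Omega|+O(t)\Bigr),\qquad t\to0^+.
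\]
So $\Omega$ has the volume and the surface area of $B$. By the equality case of the isoperimetric inequality, $\Omega=B$ after a translation. Part (i) then gives $\overline V=q$.

Let $u$ be the normalized ground state of $-\Delta+q(|x|)$, which is positive and radial. Then $\int_B(V-q(|x|))u^2=0$, and so
\[
\int_B\bigl(|\nabla u|^2+Vu^2\bigr)=E_1\bigl(q(|\cdot|)\bigr)=E_1(V).
\]
Hence $u$ is also a ground state of $-\Delta+V$. Subtracting the two eigenvalue equations gives $(V-q(|x|))u=0$.
\end{proof}

\section{A Green identity and large angular momenta}\label{sec:green}

\subsection{The Green identity}

In Sections~\ref{sec:green}--\ref{sec:trace} we put $\nu=\ell+\frac12$. We recall some standard facts, for which see \cite{KST,Se}. Equation \eqref{eq:radial} has a regular solution $\varphi(x,\lambda;q)$, with $\varphi\sim x^{\ell+1}$ and $\varphi'\sim(\ell+1)x^\ell$ at the origin. Every solution is $O(x^{-\ell})$ there, with derivative $O(x^{-\ell-1})$. The function $\varphi(1,\cdot\,;q)$ is entire of order $\frac12$, and its zeros are simple and are the eigenvalues. Its quotient by $\varphi(1,\cdot\,;0)$ tends to $1$ as $\lambda\to-\infty$. Finally, the $n$-th eigenvalue equals $(n+\frac\ell2)^2\pi^2-\ell(\ell+1)+\int_0^1q+o(1)$. With Hadamard's factorization theorem, as in \cite[Lemma~A.3]{GGHN}, these facts give
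\begin{equation}\label{eq:iso}
q\sim_\ell\tilde q\quad\Longrightarrow\quad\varphi(1,\cdot\,;q)=\varphi(1,\cdot\,;\tilde q)\quad\text{and}\quad\int_0^1\zeta\,dx=0 .
\end{equation}
Let $\psi(x,\lambda;q)$ be the solution with $\psi(1)=0$ and $\psi'(1)=-1$.

\begin{lemma}\label{lem:green}
For all $q,\tilde q\in L^2(0,1)$ and $\lambda\in\C$,
\[
\varphi(1,\lambda;\tilde q)-\varphi(1,\lambda;q)=\int_0^1\zeta(x)\,\varphi(x,\lambda;q)\,\psi(x,\lambda;\tilde q)\,dx .
\]
\end{lemma}

\begin{proof}
Mark the solutions for $\tilde q$ with a tilde. The function $\varphi'\tilde\psi-\varphi\tilde\psi'$ has derivative $-\zeta\varphi\tilde\psi$ and equals $\varphi(1)$ at $x=1$. At the origin it has the same limit as the constant $\tilde\varphi'\tilde\psi-\tilde\varphi\tilde\psi'=\tilde\varphi(1)$.
\end{proof}

If $q\sim_\ell\tilde q$, we thus have
\begin{equation}\label{eq:orth}
\int_0^1\zeta\,\varphi\,\tilde\psi\,dx=0\qquad\text{for all }\lambda .
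\end{equation}
When using \eqref{eq:orth} we are free to multiply $\varphi$ and $\tilde\psi$ by constants. The potential $\tilde q$ enters through a solution that vanishes at $x=1$. This is why a bound on $\|\tilde q\|_*$ will be enough.

\subsection{Proof of Proposition~\ref{prop:large}}

Fix $s>0$ and take $\lambda=-k^2$ with $k=s\nu$. The free equation has the positive solutions
\[
\varphi_0(x)=\sqrt x\,I_\nu(kx),\qquad
\psi_0(x)=\sqrt x\Bigl(K_\nu(kx)-\frac{K_\nu(k)}{I_\nu(k)}I_\nu(kx)\Bigr),
\]
with $\varphi_0'\psi_0-\varphi_0\psi_0'=1$. Their product $g=\varphi_0\psi_0$ is the diagonal of the Green function of $H_\ell(0)+k^2$. It decreases with $k$, so comparison with $k=0$ gives
\begin{equation}\label{eq:g}
0\le g(x)\le\frac{x(1-x^{2\nu})}{2\nu}\le\min\Bigl(\frac1{2\nu},1-x\Bigr)\le\sqrt{\frac{1-x}{2\nu}} .
\end{equation}
After normalization, $\varphi$ and $\tilde\psi$ solve
\begin{align*}
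\varphi(x)&=\varphi_0(x)+\int_0^x\bigl[\varphi_0(x)\psi_0(t)-\psi_0(x)\varphi_0(t)\bigr]q(t)\varphi(t)\,dt,\\
\tilde\psi(x)&=\psi_0(x)+\int_x^1\bigl[\varphi_0(t)\psi_0(x)-\psi_0(t)\varphi_0(x)\bigr]\tilde q(t)\tilde\psi(t)\,dt .
\end{align*}
Each bracket lies between $0$ and its first term. By \eqref{eq:g}, both $\int g|q|$ and $\int g|\tilde q|$ are at most $M/\sqrt{2\nu}$. Gronwall's lemma, applied to $\varphi/\varphi_0$ and $\tilde\psi/\psi_0$, now gives $\varphi\tilde\psi=g\,(1+O(\nu^{-1/2}))$, uniformly in $x$ and in the pair.

As $\nu\to\infty$ we have $2\nu I_\nu(\nu z)K_\nu(\nu z)\to(1+z^2)^{-1/2}$ \cite[\S10.41]{DLMF}. Moreover $I_\nu(kx)\le x^\nu I_\nu(k)$. Hence $2\nu\varphi\tilde\psi\to x(1+s^2x^2)^{-1/2}$ pointwise and boundedly, and therefore in $L^2(0,1)$. By \eqref{eq:orth}, any weak limit point $\eta$ of the directions satisfies
\[
\int_0^1\frac{x\,\eta(x)}{\sqrt{1+s^2x^2}}\,dx=0\qquad\text{for all }s>0 .
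\]
Expanding at $s=0$, we see that $x\eta$ is orthogonal to all polynomials in $x^2$. Thus $\eta=0$. \qed

\section{Transformation operators and two spectra}\label{sec:two}

\subsection{High energy estimates}

Put $u_\ell(z)=\sqrt{\pi z/2}\,J_\nu(z)$ and $k_n=(n+\frac\ell2)\pi$ for $n\geq 1$.

\begin{lemma}\label{lem:high}
Suppose that $q\sim_\ell\tilde q$, and let $\beta_n=\int_0^1\zeta(x)u_\ell(k_nx)^2dx$.
\begin{enumerate}[(i)]
\item If the pair is $M$-admissible, then $|\beta_n|\le C(\ell,M)\,n^{-3/4}\|\zeta\|$.
\item In all cases, $\sum n^2\beta_n^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=u_\ell$, $v(z)=-\sqrt{\pi z/2}\,Y_\nu(z)$, $\omega(z)=z/(1+z)$ and $k=k_n$. Then $|u|\le C\omega^{\ell+1}$ and $|v|\le C\omega^{-\ell}$. For $z\ge1$ the derivatives $u',v'$ are bounded, and
\[
u(z)=\sin(z-\tfrac{\ell\pi}2)+O(z^{-1}),\qquad v(z)=\cos(z-\tfrac{\ell\pi}2)+O(z^{-1}).
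\]
In particular $u(k)=O(1/n)$ and $|v(k)|\to1$. As $|\beta_n|\le C\|\zeta\|$, we may assume that $n$ is large.

The kernel $\mathcal K(t,s)=u(kt)v(ks)-v(kt)u(ks)$ satisfies
\begin{equation}\label{eq:K}
|\mathcal K(t,s)|\le C\,\omega(kt)^{\ell+1}\omega(ks)^{-\ell}\,\omega(k(1-s)),\qquad0<s\le t\le1 .
\end{equation}
Indeed, the last factor matters only for $s\ge\frac12$, and there $|\mathcal K(t,s)|\le C\min(1,k(t-s))$. At $\lambda=k^2$ we normalize the solutions by
\[
\varphi(x)=u(kx)+\frac1k\int_0^x\mathcal K(x,t)\,q\varphi\,dt,\qquad
\tilde\psi(x)=\mathcal K(1,x)+\frac1k\int_x^1\mathcal K(t,x)\,\tilde q\tilde\psi\,dt .
\]
Set $r_n(x)=\varphi(x)\tilde\psi(x)-u(kx)\mathcal K(1,x)$. Then \eqref{eq:orth} reads
\begin{equation}\label{eq:beta}
v(k)\beta_n=u(k)\int_0^1\zeta(x)\,u(kx)v(kx)\,dx+\int_0^1\zeta\,r_n\,dx .
\end{equation}

(i) Since $\omega(z)\le z^{1/4}$, the Cauchy--Schwarz inequality gives
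\[
\frac1k\int_0^1\omega(k(1-t))\,|\tilde q(t)|\,dt\le\sqrt2\,k^{-3/4}\|\tilde q\|_* .
\]
Apply Gronwall's lemma to $|\varphi|\,\omega(kx)^{-\ell-1}$ and to $|\tilde\psi|\,\omega(kx)^\ell/\omega(k(1-x))$, using \eqref{eq:K}. We obtain
\[
|\varphi(x)-u(kx)|\le Ck^{-1}\omega(kx)^{\ell+1},\qquad|\tilde\psi(x)-\mathcal K(1,x)|\le Ck^{-3/4}\omega(kx)^{-\ell},
\]
with $C=C(\ell,M)$. Thus $|r_n|\le Cn^{-3/4}$, and \eqref{eq:beta} gives (i).

(ii) The constants may now depend on $\|q\|$ and $\|\tilde q\|$. One iteration of each integral equation yields
\[
\int_0^1\zeta r_n\,dx=\frac1k\iint_{0<s<t<1}\bigl[q(s)\zeta(t)+\zeta(s)\tilde q(t)\bigr]\Pi_n(s,t)\,ds\,dt+O(k^{-2}),
\]
where $\Pi_n(s,t)=u(ks)\mathcal K(t,s)\mathcal K(1,t)$ is uniformly bounded. Up to $O((1+ks)^{-1})$, it is the product of the sines of $ks-\frac{\ell\pi}2$, $k(t-s)$ and $k(1-t)$. These angles add up to $n\pi$, so
\[
\Pi_n=\tfrac{(-1)^{n+1}}4\bigl[(-1)^\ell\sin2ks+\sin2k(t-s)+\sin2k(1-t)\bigr]+O\bigl((1+ks)^{-1}\bigr).
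\]
Similarly $u(kx)v(kx)=\frac12(-1)^\ell\sin2kx+O((1+kx)^{-1})$.

Since $2k_n\in\pi\N$, the sines produce Fourier coefficients of functions in $L^2(0,1)$, which are square summable. The remainders are bounded by $F(k_n)$, where $F(k)=\int_0^1f(s)(1+ks)^{-1}ds$ with $0\le f\in L^2(0,1)$. The function $F$ is nonincreasing, and $\|F\|_{L^2(0,\infty)}\le\pi\|f\|$ by Hilbert's inequality. So the remainders are square summable too, and (ii) follows from \eqref{eq:beta}.
\end{proof}

\subsection{Reduction to cosine series}

For $\operatorname{Re}z>-\frac12$ let $\mathcal H_zf(x)=\int_0^1s^zf(sx)\,ds$. By Minkowski's inequality, $\mathcal H_z$ is bounded on $L^2(0,b)$ and on $H^1(0,b)$ for every $b\le1$. For $j\ge1$ put
\[
S_jf(x)=f(x)-4jx^{2j-1}\int_x^1t^{-2j}f(t)\,dt,\qquad A_j=I-4j\,\mathcal H_{2j},
\]
and let $U_\ell=S_\ell\cdots S_1$, with $U_0=I$. We use the following results of Rundell and Sacks \cite{RS} (see also \cite{Se} and \cite[Section~4]{GGHN}). The operator $S_j$ is bounded on $L^2(0,1)$, one has $A_jS_j=I$, and
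\begin{equation}\label{eq:RS}
\int_0^1\bigl(2u_\ell(kx)^2-1\bigr)f(x)\,dx=(-1)^{\ell+1}\int_0^1\cos(2kx)\,U_\ell f(x)\,dx .
\end{equation}

Let $\ell_1<\ell_2$ have opposite parity, and let $\sigma f(x)=f(1-x)$. Writing $f_i=U_{\ell_i}f$, define
\[
\mathcal Ff=f_1+f_2+(-1)^{\ell_1}\sigma(f_1-f_2).
\]
The function $\cos j\pi x$ has parity $(-1)^j$ under $\sigma$. Therefore
\begin{equation}\label{eq:F}
\langle\mathcal Ff,\cos j\pi x\rangle=2\langle f_i,\cos j\pi x\rangle\qquad\text{if }j\equiv\ell_i\pmod2 .
\end{equation}

\begin{lemma}\label{lem:F}
If $f\in L^2(0,1)$ and $\mathcal Ff\in H^1(0,1)$, then $f\in H^1(0,1)$. If a sequence tends weakly to zero in $L^2(0,1)$ and its image under $\mathcal F$ tends to zero in norm, then the sequence tends to zero in norm.
\end{lemma}

\begin{proof}
We have $f_1=Af_2$ with $A=A_{\ell_1+1}\cdots A_{\ell_2}$. On monomials, $\mathcal H_zx^n=x^n/(n+1+z)$, and so
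\[
Ax^n=a(n+1)\,x^n,\qquad a(y)=\prod_{j=\ell_1+1}^{\ell_2}\frac{y-2j}{y+2j} .
\]
Now $|a(y)|=1$ only when $\operatorname{Re}y=0$. Hence $(1+a(y))^{-1}$ equals $\frac12$ plus a finite linear combination of fractions $(y+z)^{-r}$ with $z\in i\R$. Replacing each fraction by $\mathcal H_z^r$, we get an inverse of $I+A$ on polynomials. By density, $I+A$ is invertible on $L^2(0,b)$ and on $H^1(0,b)$.

The map $f\mapsto f_1-f_2=(A-I)f_2$ is bounded from $L^2(0,1)$ to $H^1(\frac14,1)$. Suppose that $\mathcal Ff\in H^1(0,1)$. Then
\[
(I+A)f_2=\mathcal Ff-(-1)^{\ell_1}\sigma(f_1-f_2)
\]
belongs to $H^1(0,\frac34)$, and hence so do $f_2$ and $f_1$. It follows that $f_1-f_2\in H^1(0,1)$. By the definition of $\mathcal F$, also $f_1+f_2\in H^1(0,1)$. Thus $f=A_1\cdots A_{\ell_2}f_2\in H^1(0,1)$.

For the second assertion, $f_1-f_2$ tends to zero in $L^2(\frac14,1)$ by Rellich's theorem. The same chain of deductions then applies, with ``tends to zero in $L^2$'' in place of ``belongs to $H^1$''.
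\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
By \eqref{eq:iso}, \eqref{eq:RS} and \eqref{eq:F}, all but a fixed finite number of the cosine coefficients of $\mathcal F\zeta$ are of the form $\pm4\beta_n$, for $\ell_1$ or for $\ell_2$. Lemma~\ref{lem:high}(ii) gives $\mathcal F\zeta\in H^1(0,1)$, and (ii) follows from Lemma~\ref{lem:F}.

For (i), let $\eta_r$ be a sequence of directions, and pass to a subsequence with weak limit $\eta$. By Lemma~\ref{lem:high}(i), the $j$-th cosine coefficient of $\mathcal F\eta_r$ is $O((1+j)^{-3/4})$, uniformly in $r$. Dominated convergence gives $\mathcal F\eta_r\to\mathcal F\eta$ in norm. Lemma~\ref{lem:F}, applied to $\eta_r-\eta$, shows that $\eta_r\to\eta$ in norm.
\end{proof}

\section{The trace identity}\label{sec:trace}

This section proves Theorem~\ref{thm:trace}. By Proposition~\ref{prop:two}(ii) we have $\zeta\in H^1(0,1)$, so $\zeta$ is continuous on $[0,1]$ and $\tilde q\in\cQ$. After subtracting a constant from both potentials, we assume that $q(0)=0$.

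For $\ell\in\{\ell_1,\ell_2,\ell_3\}$ and a large parameter $\kappa$, put
\[
c=\ell(\ell+1),\qquad w(x)=x^{-2}-1,\qquad k=\sqrt{\kappa^2-c}.
\]
Then $H_\ell(0)+k^2=-\partial_x^2+\kappa^2+cw$. With this choice of energies the coefficients of the three operators agree at $x=1$. Let $G_c(x,y)$ be the Green function of this operator, and let $G_0$ be the one for $c=0$. We have
\begin{gather}
G_0(x,y)-G_c(x,y)=c\int_0^1G_0(x,z)\,w(z)\,G_c(z,y)\,dz,\label{eq:res}\\
0\le G_c(x,y)\le G_0(x,y)\le\min\Bigl(x,y,\frac1{2\kappa}\Bigr)e^{-\kappa|x-y|}.\label{eq:G0}
\end{gather}

\medskip\noindent
\textbf{Step 1: the perturbation series.}
By Lemma~\ref{lem:green}, $\partial_s\log\varphi(1,-k^2;sq)$ is the integral of $q$ against the diagonal of the Green function of $H_\ell(sq)+k^2$. For large $\kappa$ we expand this Green function in its Neumann series and integrate over $0\le s\le1$. This gives
\begin{equation}\label{eq:series}
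\log\frac{\varphi(1,-k^2;q)}{\varphi(1,-k^2;0)}=\sum_{n\ge1}\frac{(-1)^{n-1}}n\,\mathcal T_n(q,c),
\end{equation}
where, with $x_{n+1}=x_1$,
\[
\mathcal T_n(q,c)=\int_{(0,1)^n}\prod_{i=1}^nq(x_i)\,G_c(x_i,x_{i+1})\,dx_1\cdots dx_n .
\]
By \eqref{eq:iso}, the sum in \eqref{eq:series} has the same value for $q$ and $\tilde q$. For $n\geq 2$, bound all kernels but one by $1/(2\kappa)$ and apply Young's inequality to the remaining one. We get $|\mathcal T_n(q,c)|\le\kappa^{-2}(2\kappa)^{1-n}\|q\|^n$. In particular,
\begin{equation}\label{eq:lin3}
\int_0^1\zeta(x)G_c(x,x)\,dx=O(\kappa^{-3}).
\end{equation}

\medskip\noindent
\textbf{Step 2: the linear term.}
We have
\[
G_c(x,x)=xI_\nu(kx)K_\nu(kx)-b_c(x),\qquad b_c(x)=\frac{K_\nu(k)}{I_\nu(k)}\,xI_\nu(kx)^2 .
\]
We claim that
\begin{equation}\label{eq:bc}
\Bigl|b_c(x)-\frac{e^{-2\kappa(1-x)}}{2\kappa}\Bigr|\le C\kappa^{-4}e^{-\kappa(1-x)/2},\qquad0<x<1 .
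\end{equation}
Since $\nu$ is a half-integer, there is a polynomial $P(y)=1+\frac c2y+\frac{c(c-2)}8y^2+\cdots$ such that
\[
\sqrt{2z/\pi}\,K_\nu(z)=e^{-z}P(1/z),\qquad\sqrt{2\pi z}\,I_\nu(z)=e^zP(-1/z)-(-1)^\ell e^{-z}P(1/z).
\]
For $x\ge\frac12$, up to a factor $1+O(e^{-k})$, this gives
\[
b_c(x)=\frac{P(1/k)P(-1/k)}{2k}\cdot e^{-2k(1-x)}\frac{P(-1/(kx))^2}{P(-1/k)^2}.
\]
As $P(y)P(-y)=1-\frac c2y^2+O(y^4)$, the first factor is $(2\kappa)^{-1}(1+O(\kappa^{-4}))$. The logarithm of the second factor is
\[
-2\kappa(1-x)-\frac{c(1-x)^2}{\kappa x}+O\Bigl(\frac{1-x}{\kappa^2}\Bigr).
\]
This proves \eqref{eq:bc} for $x\ge\frac12$. For $x\le\frac12$ both terms on its left are $O(e^{-\kappa})$, because they increase with $x$.

Next let $\rho_\nu(t)=tI_\nu(t)K_\nu(t)-\frac12$, so that $(t\partial_t)^j\rho_\nu=O((1+t)^{-2})$ for $j=0,1,2$. Since $\int\zeta=0$, the function
\[
L_\nu(t):=\int_0^1\zeta(x)\,xI_\nu(tx)K_\nu(tx)\,dx=\frac1t\int_0^1\zeta(x)\rho_\nu(tx)\,dx
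\]
satisfies
\begin{equation}\label{eq:L}
(t\partial_t)^jL_\nu(t)=O(t^{-2}),\qquad j=0,1,2 .
\end{equation}
It is also bounded near $t=0$. We shall need the classical formula
\begin{equation}\label{eq:mellin}
\int_0^\infty t^{s-1}I_\nu(t)K_\nu(t)\,dt=\frac{\Gamma(\frac s2)\Gamma(\frac{1-s}2)}{4\sqrt\pi}\,R_\nu(s),\qquad R_\nu(s)=\frac{\Gamma(\nu+\frac s2)}{\Gamma(\nu+1-\frac s2)},
\end{equation}
valid for $0<\operatorname{Re}s<1$. It follows from $I_\nu(t)K_\nu(t)=\int_0^\infty uJ_\nu(u)^2(u^2+t^2)^{-1}du$ and the Weber--Schafheitlin integral \cite[\S10.22]{DLMF}. For $1<\operatorname{Re}s<3$ the continuation of the left side is $\int_0^\infty t^{s-2}\rho_\nu\,dt$. Taking $s=2$ gives $\int_0^\infty\rho_\nu=-\nu/2$, and therefore $t^2L_\nu(t)\to-\nu\zeta(0)/2$.

Multiply \eqref{eq:lin3} by $\kappa^2$ and let $\kappa\to\infty$. Using \eqref{eq:bc}, we find $2\nu\zeta(0)+\zeta(1)=0$. This holds for more than one $\nu$, so
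\[
\zeta(0)=\zeta(1)=0 .
\]
In particular $\tilde q(0)=0$, and both $q/x$ and $\tilde q/x$ belong to $L^2(0,1)$. Since $\zeta(1)=0$, the error in \eqref{eq:bc} contributes $o(\kappa^{-5})$ when integrated against $\zeta$. Expanding $L_\nu(k)$ at $\kappa$ by means of \eqref{eq:L}, we arrive at
\begin{equation}\label{eq:linear}
\int_0^1\zeta\,G_c(x,x)\,dx=L_\nu(\kappa)-\frac c{2\kappa}L_\nu'(\kappa)-\frac1{2\kappa}\int_0^1\zeta\,e^{-2\kappa(1-x)}dx+o(\kappa^{-5}).
\end{equation}

\medskip\noindent
\textbf{Step 3: the nonlinear terms.}
From \eqref{eq:G0} and $x/z\le1+|x-z|/z$ we get
\begin{equation}\label{eq:dom}
\frac xz\,G_0(x,z)\le\Bigl(\frac1{2\kappa}+|x-z|\Bigr)e^{-\kappa|x-z|}\le\frac C\kappa\,e^{-\kappa|x-z|/2}.
\end{equation}
As $w(z)\le z^{-2}$, formula \eqref{eq:res} yields
\begin{equation}\label{eq:diff}
0\le xy\,(G_0-G_c)(x,y)\le C\kappa^{-3}e^{-\kappa|x-y|/4}.
\end{equation}
Replace the factors $G_0$ in $\mathcal T_n(q,0)$ by $G_c$ one at a time, and estimate as in Step~1. The result is
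\[
|\mathcal T_n(q,0)-\mathcal T_n(q,c)|\le Cn\,\kappa^{-4}(2\kappa)^{1-n}\|q\|^{n-2}\|q/x\|^2,\qquad n\ge2 .
\]
So the terms with $n\ge3$ in \eqref{eq:series} depend on $c$ only up to $O(\kappa^{-6})$.

For $n=2$, let $f=q/x$, extended by zero. The substitution $y=x+t/\kappa$ gives
\[
\kappa^5\bigl(\mathcal T_2(q,0)-\mathcal T_2(q,c)\bigr)=\iint f(x)f(y)\;\kappa^4xy\,(G_0^2-G_c^2)(x,y)\,dx\,dt ,
\]
and the kernel is $O(e^{-|t|})$ by \eqref{eq:G0} and \eqref{eq:diff}. Fix $x\in(0,1)$ and $t$. Then $\kappa G_0(x,y)\to\frac12e^{-|t|}$, and $\kappa G_c(x,y)$ has the same limit by \eqref{eq:diff}. By \eqref{eq:res}, \eqref{eq:dom} and dominated convergence,
\[
\kappa^3(G_0-G_c)(x,y)\longrightarrow\frac{cw(x)}4\int_\R e^{-|s|-|t-s|}ds=\frac{cw(x)}4(1+|t|)e^{-|t|}.
\]
Translations are continuous in $L^2$, and $\int_\R(1+|t|)e^{-2|t|}dt=\frac32$. Hence
\[
\mathcal T_2(q,0)-\mathcal T_2(q,c)=\frac{3c}{8\kappa^5}\int_0^1wq^2\,dx+o(\kappa^{-5}).
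\]

The same statements hold for $\tilde q$. Put $\mathcal I=\int_0^1w(\tilde q^2-q^2)\,dx$; we must show that $\mathcal I=0$. Subtracting the two series \eqref{eq:series} and using \eqref{eq:linear}, we obtain
\begin{equation}\label{eq:key}
L_\nu(\kappa)-\frac c{2\kappa}L_\nu'(\kappa)+\frac{3c\,\mathcal I}{16\,\kappa^5}=\mathcal N(\kappa)+o(\kappa^{-5}),
\end{equation}
where the function $\mathcal N$ is the same for the three angular momenta. We need no further information on $\mathcal N$.

\medskip\noindent
\textbf{Step 4: elimination of the linear term.}
Use the index $i$ for the quantities attached to $\ell_i$, and order them so that $c_1<c_2<c_3$. By \eqref{eq:L}, the function $\Lambda_i(s)=\int_1^\infty t^{s-1}L_i(t)\,dt$ is holomorphic for $\operatorname{Re}s<2$. By \eqref{eq:mellin} and Fubini's theorem, for $0<\operatorname{Re}s<1$,
\begin{equation}\label{eq:Lambda}
\Lambda_i=R_iZ-B_i,\qquad Z(s)=\frac{\Gamma(\frac s2)\Gamma(\frac{1-s}2)}{4\sqrt\pi}\int_0^1\zeta(x)x^{1-s}dx .
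\end{equation}
Here $B_i(s)=\int_0^1t^{s-1}L_i(t)\,dt$. Both $B_i$ and $R_i$ are holomorphic for $\operatorname{Re}s>0$, and $Z$ does not depend on $i$.

For $i=1,2$, subtract \eqref{eq:key} for $\ell_i$ from \eqref{eq:key} for $\ell_3$. Multiply by $\kappa^{s-1}$, integrate over $(1,\infty)$, and integrate the derivatives by parts. With \eqref{eq:Lambda}, this gives
\begin{equation}\label{eq:func}
(R_3-R_i)(s)\,Z(s)=\Psi_i(s)-\frac{s-2}2\bigl[c_3\Lambda_3(s-2)-c_i\Lambda_i(s-2)\bigr],
\end{equation}
where $\Psi_i$ is holomorphic for $0<\operatorname{Re}s<5$ and, along the real axis,
\[
\lim_{s\uparrow5}\,(5-s)\Psi_i(s)=-\tfrac3{16}(c_3-c_i)\,\mathcal I .
\]
For $\nu\ge\frac12$ and $1<s<5$ we have
\[
R_{\nu+1}(s)-R_\nu(s)=(s-1)\frac{\Gamma(\nu+\frac s2)}{\Gamma(\nu+2-\frac s2)}>0 ,
\]
so $R_3-R_i$ has no zero on the interval $(1,5)$.

The right side of \eqref{eq:func} is holomorphic for $0<\operatorname{Re}s<4$. Thus $Z$ extends meromorphically to this strip, with no pole on $(1,4)$. By \eqref{eq:Lambda}, the $\Lambda_i$ extend meromorphically to $\operatorname{Re}s<4$, with no real pole. Using \eqref{eq:func} again, $Z$ extends meromorphically to $0<\operatorname{Re}s<5$. Both equations \eqref{eq:func} persist there, and the bracket stays bounded as $s\uparrow5$.

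Finally, $R_\nu(5)=(\nu^2-\frac14)(\nu^2-\frac94)=c(c-2)$. Hence $(R_3-R_i)(5)=(c_3-c_i)(c_3+c_i-2)$, which is nonzero because $c_3\ge6$. It follows that
\[
\lim_{s\uparrow5}\,(5-s)Z(s)=-\frac{3\,\mathcal I}{16\,(c_3+c_i-2)}\qquad\text{for both }i=1\text{ and }i=2 .
\]
Since $c_1\ne c_2$, this forces $\mathcal I=0$. Theorem~\ref{thm:trace} is proved. \qed

\section{From the wave trace to integrals over chords}\label{sec:chord}

This section proves Theorem~\ref{thm:chord} and is independent of Sections~\ref{sec:green}--\ref{sec:trace}. The order $\nu$ now ranges over $\frac d2-1+\N$, and $j_{\nu,n}$ is the $n$-th positive zero of $J_\nu$. Constants may depend on $d,m,p,\chi$ and $V$.

\subsection{Lengths of orbits and zeros of Bessel functions}

The following two lemmas are proved in the appendices.

\begin{lemma}\label{lem:length}
We have $T\notin2\pi\Z$. If $T=2p'\sin(\pi m'/p')$ with integers $1\le m'\le p'/2$, then $(m',p')=(m,p)$.
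\end{lemma}

For real $0\le\nu<k$, write $\nu=k\cos\alpha$ with $0<\alpha\le\frac\pi2$, and set
\[
\Theta(\nu,k)=k(\sin\alpha-\alpha\cos\alpha)\asymp k\alpha^3 .
\]
Then $\partial_k\Theta=\sin\alpha$ and $\partial_\nu\Theta=-\alpha$. For $y\ge1$ define $\varkappa(\nu,y)$ by $\Theta(\nu,\varkappa)=\pi(y-\frac14)$, and let $\alpha=\alpha(\nu,y)$ be the corresponding angle. Thus
\begin{equation}\label{eq:kappa}
\alpha\asymp(y/\varkappa)^{1/3},\qquad\partial_\nu\varkappa=\frac\alpha{\sin\alpha},\qquad\partial_y\varkappa=\frac\pi{\sin\alpha}.
\end{equation}

\begin{lemma}\label{lem:zeros}
As $n\to\infty$, uniformly in $\nu\ge0$ and with $\varkappa,\alpha$ evaluated at $(\nu,n)$,
\[
j_{\nu,n}=\varkappa+O\Bigl(\frac1{n\alpha}\Bigr)=\varkappa\bigl(1+O(n^{-2})\bigr),\qquad\frac2{\pi j_{\nu,n}J_\nu'(j_{\nu,n})^2}=\frac{1+O(1/n)}{\sin\alpha}.
\]
\end{lemma}

\subsection{Linearization of the trace}

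Let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $-\Delta$ and $-\Delta+V$, with eigenvalues $E_i^0$ and $E_j$. Then $(E_j-E_i^0)\langle u_i,v_j\rangle=\langle Vu_i,v_j\rangle$. With $f=f_K$, Parseval's identity gives
\begin{multline*}
\sum_jf(E_j)-\sum_if(E_i^0)-\sum_if'(E_i^0)\langle Vu_i,u_i\rangle\\
=\sum_{i,j}|\langle u_i,v_j\rangle|^2\bigl[f(E_j)-f(E_i^0)-f'(E_i^0)(E_j-E_i^0)\bigr].
\end{multline*}
Each term on the right has modulus at most $\|f''\|_\infty|\langle Vu_i,v_j\rangle|^2$, and it vanishes unless $E_i^0\le4K^2$ or $E_j\le4K^2$. There are $O(K^d)$ such eigenvalues. Summation over the other index gives at most $\|f''\|_\infty\|V\|_\infty^2=O(K^{-2})$. So the right side is $O(K^{d-2})$.

Take for $(u_i)$ the basis given by separation of variables. The pair $(\nu,n)$ contributes the eigenvalue $j_{\nu,n}^2$, with multiplicity $\frac2{(d-2)!}\nu^{d-2}+O((1+\nu)^{d-3})$. By the addition theorem for spherical harmonics, the average of $\langle Vu_i,u_i\rangle$ over the corresponding eigenfunctions is
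\[
\mu_{\nu,n}=\frac2{J_\nu'(j_{\nu,n})^2}\int_0^1r\,\overline V(r)J_\nu(j_{\nu,n}r)^2dr,\qquad|\mu_{\nu,n}|\le\|V\|_\infty .
\]
Moreover $f'(k^2)=\frac{iT}{2k}e^{iTk}\chi(k/K)+O(K^{-2})$. We conclude that
\begin{equation}\label{eq:S}
\sum_j\bigl[f(E_j)-f(E_j^0)\bigr]=\frac{iT}{(d-2)!}\,K^{d-3}S+O(K^{d-2}\log K),
\end{equation}
where
\[
S=\sum_{\nu,n}g(\nu,j_{\nu,n})\,\mu_{\nu,n},\qquad g(\nu,k)=K^{3-d}\nu^{d-2}k^{-1}\chi(k/K)e^{iTk}.
\]
Only $\nu,n=O(K)$ occur in $S$, and there $g$ and $\partial_kg$ are bounded. It remains to compute $S$ up to $o(K^{3/2})$.

\subsection{Asymptotics of the linear term}

\textbf{Step 1: an exact formula for $\mu_{\nu,n}$.}
Let $a=\mathcal A\overline V$. Extend $a$ to $\R$ by $a(-b)=(-1)^da(b)$ for $b>0$, and by zero outside $[-1,1]$. Put $\hat a(\xi)=\int a(b)e^{-i\xi b}db$. The formulas of Neumann and Bessel \cite[\S10.9]{DLMF} read
\[
J_\nu(z)^2=\frac2\pi\int_0^{\pi/2}J_{2\nu}(2z\cos\theta)\,d\theta,\qquad J_{2\nu}(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(2\nu\tau-z\sin\tau)}d\tau .
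\]
The first one gives $\int_0^1r\overline VJ_\nu(kr)^2dr=\frac2\pi\int_0^1a(b)J_{2\nu}(2kb)\,db$. The second one applies because $2\nu$ is an integer, which has the parity of $d$. We obtain
\begin{equation}\label{eq:mu}
\mu_{\nu,n}=\frac{2\,h(\nu,j_{\nu,n})}{\pi j_{\nu,n}J_\nu'(j_{\nu,n})^2},\qquad h(\nu,k)=\frac k\pi\int_{-\pi/2}^{\pi/2}\hat a(2k\sin\tau)e^{2i\nu\tau}d\tau .
\end{equation}

To estimate $\hat a$, note that $\int_0^1a(b)e^{-i\xi b}db=\int_0^1r\overline V(r)\mathcal E(\xi r)\,dr$, where $\mathcal E(z)=\int_0^1e^{-izt}(1-t^2)^{-1/2}dt$. The endpoint expansions of this integral give, for all $z>0$ and with a constant $c_0$,
\[
\mathcal E(z)=\frac1{iz}+c_0\frac{e^{-iz}}{\sqrt z}+O(z^{-3/2}),\qquad\mathcal E'(z)=-ic_0\frac{e^{-iz}}{\sqrt z}+O(z^{-3/2}).
\]
By Plancherel's theorem, there is a constant $\gamma$ such that
\begin{equation}\label{eq:ahat}
\hat a(\xi)=\frac\gamma\xi+e(\xi),\qquad\int_{|\xi|\ge1}|\xi|\bigl(|e|^2+|e'|^2\bigr)d\xi<\infty .
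\end{equation}
In particular,
\begin{equation}\label{eq:log}
\int_{|\xi|\le CK}\bigl(|\hat a|+|\hat a'|\bigr)d\xi=O(\log K).
\end{equation}

\medskip\noindent
\textbf{Step 2: removing the edges and the high frequencies.}
Let $N=K^{2/5}$, and let $\rho$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Inserting the factor $\rho(\nu/N)\rho(n/N)$ in $S$ affects $O(KN)$ bounded terms, so it costs $O(K^{7/5})$.

Let $\beta\in C_c^\infty(-\varepsilon,\varepsilon)$ be equal to $1$ on $[-\varepsilon/2,\varepsilon/2]$. The number $\varepsilon>0$ will be chosen small in Steps 4 and 5, independently of $K$. Write $h=h^\flat+h^\sharp$ by inserting $\beta(\tau)$ and $1-\beta(\tau)$ in \eqref{eq:mu}. We claim that
\begin{equation}\label{eq:sharp}
\sum_{\nu\ge N,\ K\le j_{\nu,n}\le2K}|h^\sharp(\nu,j_{\nu,n})|^2=o(K).
\end{equation}
The term $\gamma/\xi$ in \eqref{eq:ahat} contributes $O(1/\nu)$ to $h^\sharp$, after one integration by parts. Its share in \eqref{eq:sharp} is $O(K/N)$. Let $h_e$ be the contribution of $e$. By Bessel's inequality in $\nu$ and by \eqref{eq:ahat},
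\[
\sum_\nu\int_{K/2}^{3K}\bigl(|h_e|^2+|\partial_kh_e|^2\bigr)dk\le C_\varepsilon K^2\int_{|\xi|\ge K\sin(\varepsilon/2)}\bigl(|e|^2+|e'|^2\bigr)d\xi=o(K).
\]
For $\nu\ge\frac12$ the zeros of $J_\nu$ are at least $\pi$ apart. Sobolev's inequality on unit intervals centered at these zeros now gives \eqref{eq:sharp}.

By Lemma~\ref{lem:zeros} and \eqref{eq:kappa}, the factor multiplying $h$ in \eqref{eq:mu} is $O((K/n)^{1/3})$. The sum of its squares over $(\nu,n)$ is $O(K^2)$. By the Cauchy--Schwarz inequality, $h^\sharp$ contributes $o(K^{3/2})$ to $S$.

\medskip\noindent
\textbf{Step 3: replacing the zeros.}
By \eqref{eq:log}, the function $gh^\flat$ and its derivative in $k$ are $O(\log K)$. We replace $j_{\nu,n}$ by $\varkappa(\nu,n)$, and the factor in \eqref{eq:mu} by $1/\sin\alpha$. By Lemma~\ref{lem:zeros}, each term changes by $O(n^{-1}(K/n)^{2/3}\log K)$. The sum of these errors over $n\ge N$ and $\nu\le2K$ is $O(K^{7/5}\log K)$. Therefore $S=S_1+o(K^{3/2})$, with
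\[
S_1=\sum_{\nu,n}\rho(\nu/N)\rho(n/N)\,\frac{g(\nu,\varkappa)\,h^\flat(\nu,\varkappa)}{\sin\alpha}.
\]

\medskip\noindent
\textbf{Step 4: Poisson summation.}
Write out $\hat a$ as an integral. Then $S_1$ is the integral, against $a(b)\beta(\tau)\,db\,d\tau$, of sums over $(\nu,n)$ with a smooth amplitude of polynomial size in $K$ and with phase
\[
\Phi(\nu,y)=t\,\varkappa(\nu,y)+2\nu\tau,\qquad t=T-2b\sin\tau .
\]
By \eqref{eq:kappa},
\[
\nabla\Phi=\Bigl(\frac{t\alpha}{\sin\alpha}+2\tau,\ \frac{\pi t}{\sin\alpha}\Bigr).
\]
Since $T\notin2\pi\Z$, we can choose $0<2\delta<\alpha_0$ so that $T\alpha/\sin\alpha$ avoids $2\pi\Z$ for $0\le\alpha\le2\delta$. We split the amplitude smoothly into a part with $\alpha\le2\delta$ and a part with $\alpha\ge\delta$.

In the first part $\nu\asymp K$, and we keep $y=n$ fixed. From $\tan\alpha-\alpha=\pi(y-\frac14)/\nu$ we get
\[
\nu\,\partial_\nu\alpha=-\frac{\tan\alpha-\alpha}{\tan^2\alpha},
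\]
which is $\alpha$ times a smooth function on $[0,2\delta]$. Hence each derivative in $\nu$ of the amplitude, or of $\partial_\nu\Phi$, gains a factor $K^{-1}$, uniformly in $n$. For small $\varepsilon$, the derivative $\partial_\nu\Phi$ stays at a positive distance from $2\pi\Z$. Poisson summation in $\nu$ and repeated integration by parts show that this part is $O(K^{-\infty})$.

In the second part, $\varkappa$ and $\alpha$ are smooth up to $\nu=0$, and they are homogeneous of degrees $1$ and $0$ in $(\nu,y-\frac14)$. Each derivative of the amplitude, or of $\nabla\Phi$, gains at least a factor $N^{-1}$. We use Poisson summation in both variables:
\[
\sum_{\nu,n}F(\nu,n)=\sum_{(m',p')\in\Z^2}(-1)^{m'd}\iint F(\nu,y)\,e^{-2\pi i(m'\nu+p'y)}d\nu\,dy .
\]
At $\tau=0$, the equation $\nabla\Phi=2\pi(m',p')$ means that $\alpha=\pi m'/p'$ and $T=2p'\sin\alpha$. By Lemma~\ref{lem:length}, its only solution with $\delta\le\alpha\le\frac\pi2$ is $(m',p',\alpha)=(m,p,\alpha_0)$.

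Fix $\eta\in C_c^\infty(2\delta,\frac\pi2)$ equal to $1$ near $\alpha_0$. By compactness, for small $\varepsilon$ we have
\[
|\nabla\Phi-2\pi(m',p')|\ge C^{-1}(1+|m'|+|p'|),
\]
unless $(m',p')=(m,p)$ and $\alpha\notin\operatorname{supp}(1-\eta)$. So, up to $O(K^{-\infty})$, only the term $(m,p)$ remains, with the cutoff $\eta(\alpha)$. In this term we use the variables $(k,\alpha)$, where $k=\varkappa$ and $d\nu\,dy=\pi^{-1}k\sin^2\!\alpha\,d\alpha\,dk$. Up to $O(K^{-\infty})$, the sum $S_1$ equals
\[
\frac{(-1)^{md}i^{-p}}{\pi^2K^{d-3}}\iiint k^{d-1}\chi\Bigl(\frac kK\Bigr)\eta(\alpha)\cos^{d-2}\!\alpha\,\sin\alpha\;\beta(\tau)\,\hat a(2k\sin\tau)\,e^{ik\phi}\,d\alpha\,d\tau\,dk,
\]
where $\phi=T+2(\tau-\pi m)\cos\alpha-2p(\sin\alpha-\alpha\cos\alpha)$.

\medskip\noindent
\textbf{Step 5: the main term.}
We have $\partial_\alpha\phi=-2(\tau-\pi m+p\alpha)\sin\alpha$. The only critical point is $\alpha_\tau=\alpha_0-\tau/p$. There $\partial_\alpha^2\phi=-2p\sin\alpha_\tau$, and the critical value is
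\[
\phi_c(\tau)=T-2p\sin\alpha_\tau=2b_0\tau+\frac{\sin\alpha_0}p\,\tau^2+O(\tau^3),\qquad b_0=\cos\alpha_0 .
\]
By stationary phase, the integral in $\alpha$ equals $k^{-1/2}e^{ik\phi_c(\tau)}(D(\tau)+O(k^{-1}))$, uniformly in $\tau$. Here $D$ is smooth and
\[
D(0)=e^{-i\pi/4}\sqrt{\pi\sin\alpha_0/p}\;\cos^{d-2}\!\alpha_0 .
\]
By \eqref{eq:log}, the remainder contributes $O(K^{1/2}\log K)$ to $S_1$.

In terms of $z=2\sin\tau$, write $\phi_c=b_0z+z^2\vartheta(z)$ and $\beta D/\cos\tau=D_1(z)$. Both $\vartheta$ and $D_1$ are smooth, $\vartheta(0)>0$, and $D_1$ is supported in $|z|\le2\varepsilon$. The substitutions $k=Ks$ and $\xi=kz$ give
\begin{equation}\label{eq:main}
K^{-3/2}S=\frac{(-1)^{md}i^{-p}}{2\pi^2}\int_\R\hat a(\xi)e^{ib_0\xi}M_K(\xi)\,d\xi+o(1),
\end{equation}
where
\[
M_K(\xi)=\int s^{d-\frac52}\chi(s)\,D_1\Bigl(\frac\xi{Ks}\Bigr)\exp\Bigl[\frac{i\xi^2}{Ks}\,\vartheta\Bigl(\frac\xi{Ks}\Bigr)\Bigr]ds .
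\]
We compare $M_K(\xi)$ with $M_\infty(\xi/\sqrt K)$, where
\[
M_\infty(x)=D(0)\int s^{d-\frac52}\chi(s)\,e^{i\vartheta(0)x^2/s}ds
\]
is a Schwartz function with $M_\infty(0)=D(0)$.

For $|\xi|\le K^{3/5}$ the difference is $O(|\xi|/K+|\xi|^3/K^2)=O(K^{-1/5})$. For larger $\xi$, note that the derivative of $s^{-1}\vartheta(\xi/(Ks))$ in $s$ is $-s^{-2}(\vartheta+z\vartheta')$. If $\varepsilon$ is small, this stays away from zero on the support of the integrand. Integration by parts then gives $M_K(\xi)=O((\xi^2/K)^{-6})$. Hence both functions are $O(|\xi|^{-2})$ for $|\xi|\ge K^{3/5}$.

By \eqref{eq:log} and the boundedness of $\hat a$, we may thus replace $M_K(\xi)$ by $M_\infty(\xi/\sqrt K)$ in \eqref{eq:main}. The integral becomes $2\pi D(0)$ times the convolution of $a$ with an approximate identity, evaluated at $b_0$. Since $a$ is bounded and continuous at $b_0$,
\[
\lim_{K\to\infty}K^{-3/2}S=\frac{(-1)^{md}i^{-p}}\pi\,D(0)\,a(b_0).
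\]
Together with \eqref{eq:S}, this is \eqref{eq:chord}. \qed

\section{Conclusion}

Eigenvalues alone determine a radial potential globally in the two situations studied here. Three labelled spectra are enough for potentials in $\cQ$, provided that two of the angular momenta have opposite parity and the third is large. The unlabelled spectrum is enough for bounded potentials, even against non-radial competitors on other domains.

Three questions are not settled by our arguments. The first is whether $\ell_*$ in Theorem~\ref{thm:three} can be chosen independently of $M$. The second is whether part (i) of that theorem holds for every $q\in L^2(0,1)$; the integrals in \eqref{eq:trace} may then diverge at the origin. The third is whether Theorem~\ref{thm:ball} extends to square-integrable potentials, whose integrals over individual chords need not exist.

\appendix

\section{Proof of Lemma~\ref{lem:length}}

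The number $T$ is algebraic and nonzero, so it is not in $2\pi\Z$. Suppose that $p\sin(\pi m/p)=p'\sin(\pi m'/p')$. Put $x=|1-e^{2\pi im/p}|^2$ and $x'=|1-e^{2\pi im'/p'}|^2$, so that $p^2x=p'^2x'$. Then $x$ and $x'$ generate the same number field, of degree $(p-1)/2\ge2$. In particular the order $r$ of the root of unity $e^{2\pi im'/p'}$ is at least $3$.

The norm of $x'$ from this field to $\mathbb Q$ is the value $c$ of the $r$-th cyclotomic polynomial at $1$, which is either $1$ or a prime. Likewise the norm of $x$ is $p$. Taking norms gives $p/c=(p'/p)^{p-1}$. If $c\ne p$, the left side has $p$-adic valuation $1$, which is not a multiple of $p-1$. So $c=p$ and $p'=p$, and then $m'=m$. \qed

\section{Proof of Lemma~\ref{lem:zeros}}

Write $H_\nu^{(1)}(k)=|H_\nu^{(1)}(k)|\,e^{i\theta_\nu(k)}$, with $\theta_\nu$ continuous and $\theta_\nu(0^+)=-\frac\pi2$. By \cite[\S\S10.18, 10.21]{DLMF},
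\[
\theta_\nu'(k)=\frac2{\pi k|H_\nu^{(1)}(k)|^2}>0,\qquad\theta_\nu(j_{\nu,n})=(n-\tfrac12)\pi,
\]
and $\theta_\nu(k)=k-\frac{\nu\pi}2-\frac\pi4+o(1)$ as $k\to\infty$. At a zero $j$ of $J_\nu$ it follows that $\frac\pi2\,jJ_\nu'(j)^2=\theta_\nu'(j)$.

In the variable $s=\log k$, Bessel's equation is $y''+Fy=0$ with $F=e^{2s}-\nu^2$. The Liouville--Green theorem \cite[Chapter~6, Theorem~2.2]{Ol} gives a solution $F^{-1/4}e^{i\Theta}(1+\epsilon)$ for $k>\nu$, with $|\epsilon|\le e^{\mathcal V}-1$. Here
\[
\mathcal V=\int_s^\infty\bigl|F^{-1/4}(F^{-1/4})''\bigr|\le C\int_k^\infty\frac{x^3\,dx}{(x^2-\nu^2)^{5/2}}\le\frac{C}{k\sin^3\alpha}\le\frac{C'}\Theta .
\]
Comparison at $k=\infty$ identifies this solution with $\sqrt{\pi/2}\,e^{i\pi/4}H_\nu^{(1)}$. Therefore, for large $\Theta$ and uniformly in $\nu$,
\[
\theta_\nu(k)=\Theta-\tfrac\pi4+O(1/\Theta),\qquad\theta_\nu'(k)=\sin\alpha\,\bigl(1+O(1/\Theta)\bigr).
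\]
Since $\theta_\nu$ is increasing, $j_{\nu,n}=\varkappa(\nu,y)$ for some $y=n+O(1/n)$. By \eqref{eq:kappa}, the derivatives
\[
\partial_y\log\varkappa=\frac\pi{\varkappa\sin\alpha},\qquad\partial_y\log\sin\alpha=\frac{\pi\cos^2\alpha}{\varkappa\sin^3\alpha}
\]
are $O(1/y)$. So $\varkappa$ and $\sin\alpha$ change by factors $1+O(n^{-2})$ between $n$ and $y$, and $\varkappa$ changes by $O(1/(n\alpha))$. The lemma follows. \qed

\end{document}
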